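\documentclass[reqno,a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\nn}{\mathbb N}
\newcommand{\zz}{\mathbb Z}
\newcommand{\sph}{\mathbb S^2}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\bd}{\mathbf d}
\newcommand{\bff}{\mathbf f}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fP}{\mathfrak P}
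\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathsf E}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Decay for Teukolsky on Kerr-AdS]{Boundedness and logarithmic decay for the Teukolsky system on Kerr-anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Teukolsky equations of spin $\pm2$ on Kerr-anti-de Sitter spacetimes, coupled by the boundary conditions which fix the conformal metric at infinity. We show that all smooth solutions remain bounded and decay faster than any inverse power of $\log t$, with a finite loss of derivatives, on every black hole satisfying the strict Hawking-Reall bound. The rotation need not be small. Such estimates were previously available only for non-rotating black holes. The proof rests on a conserved current, built from the Teukolsky-Starobinsky identities, which gives a positive energy at high frequencies.
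\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A wave outside a black hole in an asymptotically anti-de Sitter spacetime cannot disperse. It is reflected at the conformal boundary, and it can only lose energy by crossing the horizon. If the black hole rotates, the wave may instead extract energy from it on each return. Hawking and Reall \cite{HR} observed that this does not happen when the Killing field generating the horizon is timelike in the whole exterior, and they argued that such black holes should be stable. For a Kerr-anti-de Sitter black hole with rotation parameter $a$, horizon radius $r_+$ and cosmological constant $-3k^2$, their condition reads
\begin{equation}\label{eq:HR}
|a|<kr_+^2 .
\end{equation}

For scalar fields, the situation is well understood. Holzegel and Smulevici proved that solutions of the Klein-Gordon equation decay logarithmically under \eqref{eq:HR}, and that no better rate holds \cite{HS13,HS14}. Growing solutions beyond the bound were constructed by Dold \cite{Dold}. For gravitational perturbations, instability beyond the bound was found in \cite{GHIW}, and the numerical study \cite{CDHLS} supports stability below it.

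The gauge invariant part of a gravitational perturbation is described by two curvature components $\alpha^{[\pm2]}$. They solve the Teukolsky equations, and the boundary conditions couple them. Graf and Holzegel \cite{GH} posed the problem of proving that solutions of this system decay logarithmically under the Hawking-Reall bound. They proved mode stability under the further assumption that $|a|k\le 1/20$ or $|a|\le kr_+^2/4$, and Graf \cite{Graf} excluded stationary modes with large azimuthal number under \eqref{eq:HR}. For $a=0$, Graf and Holzegel solved the problem \cite{GH2} and showed that the rate is sharp \cite{GH3}. To our knowledge, neither boundedness nor decay has been shown for any $a\neq0$. This contrasts with the asymptotically flat case, where decay is known in the full subextremal range \cite{STdC,Millet}.

Mode stability is far from sufficient here. Null geodesics are stably trapped between the potential barrier and the boundary, so one expects resonances exponentially close to the real axis. Any error term which does not vanish identically on the real axis could then move them across it. This rules out treating the rotation as a perturbation, as is possible on slowly rotating Kerr \cite{DHR,Ma}. One needs an exact conservation law with a sign, and the Teukolsky equations have no obvious one.

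We obtain it from the mechanism which H\"afner and Klein \cite{HK} used to prove positivity of the Unruh state for Teukolsky fields on Kerr. They pair the fields of spin $+2$ and $-2$, which gives a conserved but indefinite form. They then relate the two fields by the Teukolsky-Starobinsky identities \cite{SC,TP}, and distribute the four derivatives in these identities evenly between the two arguments. The form becomes positive when written in terms of a field of boost weight zero, with the positivity of the angular Teukolsky-Starobinsky operator as the other input. We apply this to the bulk instead of null boundaries, and to complex frequencies. The field of boost weight zero is the Chandrasekhar transform \cite{Chandra}. Conservation laws of Teukolsky-Starobinsky type at real frequencies were used before in \cite{STdC} and, with the present boundary conditions, in \cite{GH}.

The resulting energy inequality has two consequences. First, the solution of the radial equation is controlled by its Cauchy data at the conformal boundary, with only a polynomial loss in the frequency. This reduces the size of the resolvent to that of a single scalar function. Second, this function vanishes at most linearly as one approaches the real axis. The resolvent can therefore be exponentially large on the real axis, but its \emph{integral} over a unit interval is polynomially bounded. This gives boundedness. Decay follows by splitting the frequencies at a multiple of $\log t$, as in \cite{Burq,HS13}.

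Let $\sE_j(t^*)$ be the Sobolev norm of order $j$ of the regular rescalings of $\alpha^{[\pm2]}$ on a slice which crosses the future horizon, see Definition~\ref{def:solution}. Our result is the following.

\begin{theorem}\label{thm:main}
Consider a subextremal Kerr-anti-de Sitter spacetime with $|a|k<1$ which satisfies \eqref{eq:HR}. For every $j\in\nn$ there is $N_j\in\nn$ with the following property. For every $n\in\nn$ there is $C>0$ such that every smooth solution of the Teukolsky system with conformal boundary conditions satisfies
\begin{equation}\label{eq:main}
\sE_j(t^*)\le \frac{C}{\big(\log(2+t^*)\big)^{n}}\;\sE_{n+N_j}(0)\qquad\text{for all }t^*\ge0 .
\end{equation}
\end{theorem}

The case $n=0$ is uniform boundedness. Each further derivative of the data gains one power of $\log t^*$, as for $a=0$. By Sobolev embedding, the same rates hold pointwise, up to the horizon and the conformal boundary.

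\subsection{Outlook}
The estimates of \cite{GH2} for $a=0$ do not have the fixed loss $N_j$, and we have not tried to remove it. We do not treat equality in \eqref{eq:HR}, where the coercivity in Lemma~\ref{lem:freq} degenerates. Theorem~\ref{thm:main} concerns the gauge invariant quantities only. For $a=0$, the corresponding estimate is the main input in the proof of linear stability of the metric \cite{GH1}, and we expect it to play the same role for $a\ne0$.

\subsection{Structure of the paper}
Section~\ref{sec:setting} introduces the spacetime and the Teukolsky system. In Section~\ref{sec:current}, we construct the conserved current and the quadratic form which encodes the boundary conditions. Section~\ref{sec:high} contains the energy inequality and the estimates at high frequency. Bounded frequencies are treated in Section~\ref{sec:low}. The resolvent is constructed and estimated in Section~\ref{sec:resolvent}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

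\subsection{Preliminaries, notations, and conventions}
We write $\nn=\{0,1,\dots\}$ and $\jb{s}=(1+|s|^2)^{1/2}$. The positive constants $c,C$, the exponent $N$ and the constants implicit in $\lesssim$ and $O(\cdot)$ may change from line to line. They never depend on the frequencies, and they are locally uniform in the black hole parameters. A prime is the derivative of a function of one variable. Norms of functions of the radial variable $y$ are taken on $(0,1)$ with the measure $\dd y$.

\section{The Teukolsky system on Kerr-anti-de Sitter}\label{sec:setting}

\subsection{The spacetime}
Set $\Delta=(r^2+a^2)(1+k^2r^2)-2Mr$, $\Sigma=r^2+a^2\cos^2\vartheta$, $\Delta_\vartheta=1-a^2k^2\cos^2\vartheta$ and $\Xi=1-a^2k^2$. Let $r_+$ be the largest root of $\Delta$. On $r>r_+$, the metric is
\[
-\frac{\Delta}{\Sigma}\Big(\mathrm dt-\frac{a\sin^2\vartheta}{\Xi}\mathrm d\varphi\Big)^2+\frac{\Sigma}{\Delta}\mathrm dr^2+\frac{\Sigma}{\Delta_\vartheta}\mathrm d\vartheta^2+\frac{\Delta_\vartheta\sin^2\vartheta}{\Sigma}\Big(a\,\mathrm dt-\frac{r^2+a^2}{\Xi}\mathrm d\varphi\Big)^2 .
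\]
The time coordinate of \cite{GH} is $\Xi t$. By a reflection and a rescaling we may assume $a\ge0$ and $r_+=1$. Then $2M=(1+a^2)(1+k^2)$, and the parameters range over the connected set
\[
\fP=\{(a,k):\ 0\le a<k,\ ak<1\}.
\]
We put $\varepsilon=ak$, $\theta=a/k$, $b=1+\varepsilon^2$, $y=1/r\in[0,1]$, $x=-\cos\vartheta$, and
\[
Q(y)=y^4\Delta=k^2+by^2-2My^3+a^2y^4,\qquad P(x)=(1-x^2)(1-\varepsilon^2x^2).
\]
With $K_1=1+a^2y^2$, one has on $[0,1]$
\begin{align}
Q&=(1-y)\big(k^2(1+y)+(k^2+b)y^2-a^2y^3\big)\ge k^2(1-y^2),\label{eq:Qlow}\\
K_1^2-a^2Q&=\Xi K_1+2Ma^2y^3\ge\Xi .\label{eq:spacelike}
\end{align}
In particular, $Q$ is comparable to $1-y$. The coordinates
\[
\tau=t-\int_0^y\frac{K_1}{Q}\dd y,\qquad \varphi_*=\varphi-\int_0^y\frac{a\Xi y^2}{Q}\dd y
\]
are regular at the future horizon $y=1$. The level sets of $t^*=\tau+\int_0^y(k^2+y^2)^{-1}\dd y$ are spacelike.

\subsection{The Teukolsky operator and the boundary conditions}
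We use the Teukolsky equations and boundary conditions of \cite[Section 1.1]{GH}. The regular unknowns are
\[
u=r^{-3}\Delta^2\alpha^{[+2]},\qquad v=r^5\Delta^{-2}\,\overline{\alpha^{[-2]}},
\]
and both have spin weight $+2$. It is convenient to write the operators as they act on functions proportional to $\e^{-\ii\omega\tau+\ii m\varphi_*}$, with $\omega\in\cc$ and $m\in\zz$. Set
\[
K=\omega K_1-a\Xi my^2,\qquad \kappa=-\ii K,\qquad H(x)=\Xi m-a\omega(1-x^2),
\]
and
\begin{align*}
L_+&=Q\p_y^2-(Q'+2\kappa)\p_y+3\kappa'+\tfrac12Q'',\\
L_-&=Q\p_y^2+(3Q'-2\kappa)\p_y-5\kappa'+\tfrac52Q'',\\
A(\omega)&=-\p_xP\p_x+\frac{(H+P')^2}{P}-4H'-\tfrac32P''.
\end{align*}
Let $E=\exp(-\int_0^y\kappa/Q)$. To a function $v$ we always associate
\[
g=Q^2E^2v,\qquad \bd(v)=(g(0),g'(0)).
\]
The Teukolsky system is $\cP(\omega)(u,v)=0$, where
\begin{equation}\label{eq:P}
\cP(\omega)(u,v)=\big((L_+-A(\omega))u,\ (L_--A(\omega))v,\ u(0)-g(0),\ u'(0)+g'(0)\big).
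\end{equation}
This is polynomial in $\omega$ and $m$. Replacing them by $\ii\p_\tau$ and $-\ii\p_{\varphi_*}$ gives the system on spacetime. We write $\cP(\omega,\lambda)$ for the radial operator in which $A(\omega)$ is replaced by $\lambda\in\cc$.

\begin{remark}
To compare with \cite{GH}, let $R_+=Q^{-1}Eu$ and $R_-=QEv$. These are the profiles of $r\Delta\alpha^{[+2]}$ and $r\Delta^{-1}\overline{\alpha^{[-2]}}$ in the coordinates $(t,\varphi)$. The equations $(L_+-\lambda)u=0$ and $(L_--\lambda)v=0$ are equivalent to
\begin{equation}\label{eq:R}
(QR_\pm')'-\frac{(\kappa\pm Q')^2}{Q}R_\pm+\big(\pm4\kappa'+\tfrac32Q''-\lambda\big)R_\pm=0,
\end{equation}
which are the radial Teukolsky equations in the variable $y$. The boundary conditions in \eqref{eq:P} say that $R_+=R_-$ and $R_+'=-R_-'$ at $y=0$. These are the conformal boundary conditions of \cite{GH}.
\end{remark}

\begin{definition}\label{def:solution}
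A \emph{smooth solution} is a solution $(u,v)$ of the Teukolsky system which is smooth on $\{t^*\ge0\}\times[0,1]_y\times\sph$. We denote by $\sE_j(t^*)$ the sum of the $L^2([0,1]\times\sph)$-norms, on the slice of constant $t^*$, of all derivatives of $(u,v)$ of order at most $j$ with respect to $\p_\tau$, $\p_y$ and the spin-weighted connection on $\sph$.
\end{definition}

The system consists of wave equations with the same principal part and smooth coefficients. The horizon is an outflow boundary. At $y=0$, the combinations $u-Q^2v$ and $u+Q^2v$ satisfy Dirichlet and Neumann conditions. We use the following standard consequence, see \cite[Theorem 1.4]{GH} and \cite[Theorem 2.3]{Warnick}.

\begin{proposition}\label{prop:wp}
Smooth compatible data on $\{t^*=0\}$ give rise to a unique smooth solution. For $j\ge1$ it satisfies $\sE_j(t^*)\le C_j\e^{C_jt^*}\sE_j(0)$. For $j=1$, this estimate holds for all solutions of class $H^2$.
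\end{proposition}

\subsection{The angular operator}
On sections of spin weight $2$ over $\sph$, the operator $A(0)$ is elliptic and self-adjoint with smooth coefficients. For fixed $m$, we regard it as an operator on $L^2(-1,1)$. Then $A(\omega)=A(0)+\omega A_1+\omega^2A_2$, where
\[
A_1=-\frac{2a(\Xi m+P')}{1-\varepsilon^2x^2}-8ax,\qquad A_2=\frac{a^2(1-x^2)}{1-\varepsilon^2x^2}.
\]
Thus $A(\omega)$ has compact resolvent. Its eigenfunctions are the solutions of the form $(1-x)^{|m-2|/2}(1+x)^{|m+2|/2}$ times an analytic function. For real $\omega$, its eigenvalues $\lambda_l(\omega)$ are real and simple, and therefore analytic in $\omega$. We denote the real normalized eigenfunctions by $S_l(\omega)$.

For complex $\omega$, the operator is not normal. We will work with its numerical range.

\begin{definition}
Let $\cQ_m$ be the set of real quadratic polynomials $q(\omega)=\langle S,A(\omega)S\rangle$, where $S$ is a unit vector in the domain of $A(0)$. A pair $(\omega,\lambda)$ is \emph{admissible} if $\Im\omega\ge0$ and $\lambda=q(\omega)$ for some $q\in\cQ_m$. We set
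\[
\Lambda^2=1+|\omega|^2+m^2+|\lambda|,\qquad \mu=\frac{\Xi m}{1+a^2},\qquad \omega_+=a\mu,\qquad \sigma=\omega-\omega_+,\qquad\eta=\Im\omega .
\]
\end{definition}

Every $q\in\cQ_m$ has its leading coefficient $q_2$ in $[0,a^2]$ and satisfies $|q'(\omega)|\lesssim|\omega|+\jb m$. We also note that $K=\sigma K_1+\omega_+(1-y^2)$.

\begin{lemma}\label{lem:ang}
For all $q\in\cQ_m$, one has $q(\omega_+)\ge\mu^2-C\jb m$ and $q(\omega_+)\ge\theta^2\mu^2+b-6\varepsilon$.
\end{lemma}

\begin{proof}
By the symmetry $(x,m,\omega)\mapsto(-x,-m,-\omega)$, we may assume $m\ge0$. At $\omega=\omega_+$ we have $H=\mu(1+a^2x^2)$. Put $X=1-\varepsilon x^2$, $X_1=(1-\varepsilon)x$ and $G=(1+\varepsilon)(2X-mX_1)$. Using $P=X^2-X_1^2$, $P'^2=16\varepsilon^2x^2P+4\Xi^2x^2$ and $a^2=\varepsilon\theta$, a comparison of powers of $\mu$ gives
\begin{gather*}
A(\omega_+)=-\p_xP\p_x+\frac{G^2}{P}-2\varepsilon^2x^2-b-8\varepsilon+\theta^2\mu^2+\Gamma,\\
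\Gamma=\frac{\mu(1-\theta)\big(\mu(1+\theta)+4\varepsilon(1-\varepsilon)x\big)}{1-\varepsilon^2x^2}.
\end{gather*}
Since $\theta^2\mu^2+\Gamma\ge\mu^2-C\mu$, the first bound follows.

Let $m\in\{0,1\}$. Then $(2X-mX_1)^2\ge3P$. Since $\mu\le\Xi$, we also have $\Gamma\ge-4\varepsilon(1-\varepsilon)\ge-1$. The potential is therefore at least $\theta^2\mu^2+1-2\varepsilon$, which suffices.

Let $m\ge2$. Then $\mu(1+\theta)\ge2\Xi\ge4\varepsilon(1-\varepsilon)$, so $\Gamma\ge0$. Set $\tilde G=G-\varepsilon P/(1+\varepsilon x)$, and let $S$ be the lowest eigenfunction. Expanding $\int P|S'-\tilde GS/P|^2\ge0$ gives
\[
\int P|S'|^2\ge-\int\big(\tilde G'+\tilde G^2/P\big)|S|^2 .
\]
There are no boundary terms, because $S(\pm1)=0$ except at $x=1$ for $m=2$, where $\tilde G(1)=0$. Finally,
\[
-\tilde G'+\frac{G^2-\tilde G^2}{P}-2\varepsilon^2x^2-b-8\varepsilon=\Xi(m-1)\frac{1-\varepsilon x}{1+\varepsilon x}-4\varepsilon\ge(1-\varepsilon)^2-4\varepsilon=b-6\varepsilon .\qedhere
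\]
\end{proof}

For an admissible pair, we expand the radial potential in powers of $\sigma$:
\[
V:=K^2-q(\omega)Q=V_2\sigma^2+V_1\sigma+V_0 .
\]
The coefficients are real functions of $y$, with $V_2=O(1)$ and $V_1=O(\Lambda)$.

\begin{lemma}\label{lem:freq}
There are $\delta,\Lambda_0>0$ such that the following holds on $[0,1]$ for all admissible pairs with $\Lambda\ge\Lambda_0$.
\begin{enumerate}
\item $V_2|\sigma|^2-V_0\gtrsim|\sigma|^2+\Lambda^2Q$.
\item If $|\lambda|\le2\delta\Lambda^2$, then $|K|\gtrsim\Lambda$ and $|\lambda|Q\le|K|^2/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:spacelike}, $V_2=K_1^2-q_2Q\ge\Xi$. By \eqref{eq:Qlow}, $-V_0\ge(q(\omega_+)-\theta^2\mu^2)Q$. Since $\theta<1$, Lemma~\ref{lem:ang} shows that $q(\omega_+)-\theta^2\mu^2\ge c(|q(\omega_+)|+m^2)-C$. It remains to note that $\Lambda^2\lesssim1+|\sigma|^2+m^2+|q(\omega_+)|$.

(2) Suppose that $|K(y)|\le\epsilon(|\omega|+|m|)$ for some $y$, with $\epsilon$ small and fixed. Then $\omega=a\Xi my^2/K_1+O(\epsilon|m|)$. At the frequency $\Re\omega$, we therefore have $|H|\ge c|m|$ on $[-1,1]$. Hence
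\[
\Re\lambda=q(\Re\omega)-q_2\eta^2\ge cm^2-C\jb m ,
\]
and $\Lambda^2\lesssim1+|\lambda|$. This is impossible for small $\delta$ and large $\Lambda$. Thus $|K|\ge\epsilon\Lambda/2$, and the last claim follows after decreasing $\delta$.
\end{proof}

From now on $\delta$ is fixed, while $\Lambda_0$ will be increased finitely many times.

\section{The Teukolsky-Starobinsky current}\label{sec:current}

\subsection{Conservation of the current}
The identities of this subsection and the next hold for all polynomials
\[
Q=Q_0+Q_2y^2+Q_3y^3+Q_4y^4,\quad Q_0>0,\qquad \kappa=\kappa_0+\kappa_2y^2 .
\]
Let $L^\flat$ be the operator $L_+$ with $\kappa$ replaced by $-\kappa$. By the Leibniz rule,
\begin{equation}\label{eq:TS}
\p_y^4L_+=L_-\p_y^4,\qquad Q^2E^2L_-=L^\flat Q^2E^2 ,
\end{equation}
and $L^\flat$ is the formal transpose of $L_-$. The first relation is the Teukolsky-Starobinsky identity. The equation $(L^\flat-\lambda)g=\tilde f$ and its first two derivatives read
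\begin{subequations}\label{eq:chain}
\begin{align}
Qg''+(2\kappa-Q')g'+(\tfrac12Q''-3\kappa'-\lambda)g&=\tilde f,\label{eq:chain0}\\
Qg'''+2\kappa g''-(\tfrac12Q''+\kappa'+\lambda)g'+(\tfrac12Q'''-6\kappa_2)g&=\tilde f',\label{eq:chain1}\\
Qg''''+(Q'+2\kappa)g'''+(\kappa'-\tfrac12Q''-\lambda)g''&=8\kappa_2g'-12Q_4g+\tilde f''.\label{eq:chain2}
\end{align}
\end{subequations}
The same equations, with $-\kappa$ in place of $\kappa$, hold for $L_+$.

\begin{definition}
The \emph{Teukolsky-Starobinsky current} is
\[
\cW(g,u)=Q(g'''u''-g''u''')+2\kappa g''u''-8\kappa_2g'u'+12Q_4(gu'-g'u).
\]
\end{definition}

\begin{lemma}\label{lem:W}
If $(L^\flat-\lambda)g=0$ and $(L_+-\lambda)u=f_+$, then $\cW(g,u)'=-g''f_+''$.
\end{lemma}

\begin{proof}
Multiply \eqref{eq:chain2} by $u''$, multiply its analogue for $u$ by $g''$, and subtract. The left-hand side is the derivative of the first two terms of $\cW$. The right-hand side is $8\kappa_2(g'u')'-12Q_4(gu'-g'u)'-g''f_+''$.
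\end{proof}

\subsection{The boundary form}
Given $\bd=(d_0,d_1)\in\cc^2$, let $g$ and $u$ be the solutions of $(L^\flat-\lambda)g=0$ and $(L_+-\lambda)u=0$ with Cauchy data $(d_0,d_1)$ and $(d_0,-d_1)$ at $y=0$. These data satisfy the boundary conditions in \eqref{eq:P}. We define $F(\bd)=\frac12\cW(g,u)$.

By \eqref{eq:chain0} and \eqref{eq:chain1}, we have $u''=g''$ and $Qu'''=-Qg'''-6Q_3g$ at $y=0$. Therefore
\begin{equation}\label{eq:F}
F(\bd)=\big[g''(Qg'''+\kappa g''+3Q_3g)+4\kappa_2g'^2-12Q_4gg'\big]_{y=0}.
\end{equation}
Dividing $(Q,\kappa,\lambda)$ by $Q_0$ does not change the equations. For $Q_0=1$ and $\lambda_\pm=\lambda\pm Q_2$, we find $F=-c_2d_1^2+c_1d_0d_1-c_0d_0^2$ with
\begin{gather*}
c_2=4\kappa_0^3+2\kappa_0\lambda_+-4\kappa_2,\qquad c_0=\lambda_-(\kappa_0\lambda_--6\kappa_2),\\
c_1=4\kappa_0^2\lambda_-+\lambda_+\lambda_--12\kappa_0\kappa_2-12Q_4 .
\end{gather*}
Expanding $c_1^2-4c_0c_2$ and restoring $Q_0$, we see that the discriminant of $F$ is $B/Q_0^2$, where
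\begin{equation}\label{eq:B}
B=(\lambda_+\lambda_-+12\kappa_0\kappa_2-12Q_0Q_4)^2+16(\kappa_0\lambda_--6Q_0\kappa_2)(\kappa_2\lambda_--6Q_4\kappa_0).
\end{equation}

\subsection{Positivity}
The number $B$ is the angular Teukolsky-Starobinsky constant. Its positivity is known, see \cite{CTdC,GH} and \cite{HK}. We include the short proof in our normalization.

\begin{lemma}\label{lem:Bpos}
If $\omega$ is real and $\lambda$ is an eigenvalue of $A(\omega)$, then $B>0$.
\end{lemma}

\begin{proof}
The equation $A(\omega)S=\lambda S$ is the equation \eqref{eq:R} for $R_+$, with $(Q,\kappa,\lambda)$ replaced by $(P,H,-\lambda)$. For the radial and for the angular coefficients alike, \eqref{eq:B} equals
\[
(\lambda^2-b^2-12\varepsilon^2+12h_0h_2)^2+16\big(h_0(\lambda-b)+6h_2\big)\big(h_2(\lambda-b)+6\varepsilon^2h_0\big),
\]
where $h_0=\Xi m-a\omega$ and $h_2=a\omega$. We may thus use the angular coefficients in this proof. They are real, with $Q_0=1$ and $Q_3=0$.

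Let $S$ be a real eigenfunction, $u=PE^{-1}S$ and $g=P^2E^2u''''$. By \eqref{eq:TS} and parity, $u\mapsto g(-\,\cdot\,)$ maps the solution space of the equation for $u$ to itself. Computing $u''''(0)$ and $u^{(5)}(0)$ from that equation gives
\[
g(0)=c_1u(0)+2c_2u'(0),\qquad g'(0)=2c_0u(0)+c_1u'(0).
\]
The map therefore has trace zero and determinant $-B$, so its square is $B$. This says that $g''''=BP^{-2}E^2u$.

At $x=\pm1$, the functions $u$ and $g$ are analytic and vanish to orders at least $\max(0,2\mp m)$ and $\max(0,2\pm m)$, respectively. These orders add up to at least four. We can thus integrate by parts without boundary terms:
\[
B\int S^2=\int ug''''=\int u''''g=\int P^2E^2(u'''')^2 .
\]
The function $u$ has at least four zeros counted with multiplicity, so it is not a cubic polynomial. The right-hand side is therefore positive.
\end{proof}

We return to the radial coefficients. If $\omega$ and $\lambda$ are real, then $\kappa$ is imaginary, and $(L^\flat-\lambda)g=0$ implies $(L_+-\lambda)\bar g=0$.

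\begin{lemma}\label{lem:iso}
Let $\omega,\lambda$ be real and $B>0$. If the data $\bd$ of a solution $g$ satisfy $F(\bd)=0$, then $\Re(\bar d_0d_1)=0$ and $\cW(g,\bar g)=0$.
\end{lemma}

\begin{proof}
The coefficients $c_0,c_2$ are imaginary and $c_1$ is real. Hence $-\ii F(d_0,\ii\xi)$ is a real quadratic form in $(d_0,\xi)$ with positive discriminant. Its null vectors are complex multiples of real vectors. We may therefore assume that $d_0$ is real and $d_1$ is imaginary. Then $\bar g$ has the data $(d_0,-d_1)$, and $\cW(g,\bar g)=2F(\bd)=0$.
\end{proof}

\subsection{The field of boost weight zero}
At $y=1$, the exponents of $L_--\lambda$ are $0$ and $-2+2\kappa(1)/Q'(1)$. Fix $\eta_0>0$ so small that the second one has real part at most $-1$ for $\eta\ge-\eta_0$. For such $\omega$, there is a unique smooth solution $v^\inn$ of $(L_--\lambda)v=0$ on $[0,1]$ with $v^\inn(1)=1$. It is holomorphic in $(\omega,\lambda)$ and continuous in $(a,k)$. Moreover, $(L_--\lambda)v=f$ has a smooth solution for every smooth $f$.

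\begin{definition}
With $\bd^\inn=\bd(v^\inn)\neq0$, we set
\[
\Phi(\omega,\lambda)=|F(\bd^\inn)|\,/\,|\bd^\inn|^2 .
\]
For any smooth $v$, we set $\gamma_0=E^{-1}g$, $\gamma_1=E^{-1}g'$ and $\Psi=E^{-1}g''$. A dot denotes $Q\p_y=\p_z$, where $z=\int_0^y\dd y/Q\in[0,\infty)$.
\end{definition}

One computes
\begin{equation}\label{eq:Psi}
\gamma_0=Q^2Ev,\quad \gamma_1=QE\,(Q\p_y+2Q'-2\kappa)v,\quad \Psi=E\,(Q\p_y+Q'-2\kappa)(Q\p_y+2Q'-2\kappa)v .
\end{equation}
For $\eta\ge0$, the smooth function $\Psi/E$ is nonzero at $y=1$ when $v=v^\inn$. We define
\[
\cJ=\Im(\dot\Psi\bar\Psi)-4(\Im\kappa_2)|\gamma_1|^2+12Q_4\Im(\gamma_0\bar\gamma_1).
\]
For real $\omega$ we have $|E|=1$ and $\cW(g,\bar g)=2\ii\cJ$. In this case, \eqref{eq:Psi} shows that $|\Psi|$ has a limit $\Psi_\infty$ at the horizon, and that
\begin{equation}\label{eq:flux}
\lim_{y\to1}\cJ=(1+a^2)\,\sigma\,\Psi_\infty^2 .
\end{equation}

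\section{Estimates at high frequency}\label{sec:high}

In this section, $v$ is smooth on $[0,1]$ and $f=(L_--\lambda)v$. Our aims are lower bounds for $\Phi$ and the estimate
\begin{equation}\label{eq:O}
\norm v_{L^2}\lesssim\Lambda^N\big(|\bd(v)|+\norm f_{H^2}\big)\qquad\text{for all smooth }v .
\end{equation}

\subsection{Estimates at the horizon}

\begin{lemma}\label{lem:red}
Let $\eta\ge-\eta_0$ and $\lambda\in\cc$. Then $\norm v_{H^{j+1}}\lesssim\Lambda^2\norm v_{H^j}+\norm f_{H^j}$ for all $j\in\nn$, and
\begin{equation}\label{eq:near}
\norm v_{L^2}\lesssim\norm v_{L^2(0,\,1-c\Lambda^{-4})}+\norm f_{L^2}.
\end{equation}
If \eqref{eq:O} holds at $(\omega,\lambda)$ with $\eta\ge0$, then it holds uniformly on a polydisc of radius $c\Lambda^{-N}$ about this point.
\end{lemma}

\begin{proof}
Differentiating the equation $j$ times gives
\[
\big(Q^{3+j}E^2v^{(j+1)}\big)'=Q^{2+j}E^2r_j,\qquad |r_j|\lesssim|f^{(j)}|+\Lambda^2\sum_{i\le j}|v^{(i)}| .
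\]
For $y\le y_1$ we have $|E(y_1)/E(y)|^2\lesssim Q(y)/Q(y_1)$. Integration from the horizon thus yields $|v^{(j+1)}(y)|\lesssim(1-y)^{-1}\int_y^1|r_j|$, and Hardy's inequality proves the first claim. Next, $\norm v_{L^2(1-s,1)}\lesssim s^{1/2}\norm v_{H^1}$, which gives \eqref{eq:near} for $s=c\Lambda^{-4}$. Finally, a change of $(\omega,\lambda)$ of size $s$ changes $|\bd(v)|$ by a factor $1+O(s)$. It changes $f$ by a term whose $H^2$-norm is at most $Cs\norm v_{H^3}\lesssim s\Lambda^6(\norm v_{L^2}+\norm f_{H^2})$, and this can be absorbed.
\end{proof}

\subsection{Frequencies close to the principal null directions}

\begin{lemma}\label{lem:WKB}
For admissible pairs with $\Lambda\ge\Lambda_0$ and $|\lambda|\le2\delta\Lambda^2$, one has $\Phi\gtrsim1$. If in addition $\eta\le\eta_1$, then \eqref{eq:O} holds, with constants depending on $\eta_1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:freq}(2), the principal root $h=(1-\lambda Q/K^2)^{1/2}$ is smooth, with $\Re h\ge c$. We claim that $\Re(\kappa h)\ge0$. This is clear for $\eta=0$. For $\eta>0$, it holds strictly at $y=1$. If $\Re(\kappa h)$ vanished somewhere, then $V=-(\kappa h)^2$ would be nonnegative there. But $\Im V=0$ forces $V=V_0-V_2|\sigma|^2$, which is negative by Lemma~\ref{lem:freq}(1).

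For a smooth function $Z$, let $r[Z]=\e^{-\int Z}(L_--\lambda)\e^{\int Z}$. The function
\[
Z_0=\frac{\kappa(1-h)}{Q}=-\frac{\lambda}{\kappa(1+h)}
\]
solves $QZ_0^2-2\kappa Z_0=\lambda$, so $r[Z_0]=O(\Lambda)$. Set $Z_{i+1}=Z_i+r[Z_i]/(2\kappa h)$. Each step reduces the remainder by a factor $\Lambda$, in every $C^j$-norm. Hence $Z=Z_2$ satisfies $Z=Z_0+O(1)$ and $r[Z]=O(\Lambda^{-1})$. Writing $v=\e^{\int_0^yZ}\phi$, we obtain
\[
Q\phi''+\big(3Q'-2\kappa h+O(Q)\big)\phi'=\e^{-\int_0^yZ}f-r[Z]\phi .
\]
We integrate from the horizon as in Lemma~\ref{lem:red}, using $\Re(\kappa h)\ge0$. This gives
\[
\sup|\phi'|\lesssim\sup|\e^{-\int_0^yZ}f|+\Lambda^{-1}\sup|\phi| ,
\]
and for large $\Lambda$ we may replace $\sup|\phi|$ by $|\phi(0)|$. For $\eta=0$, the function $Z_0$ is imaginary. Comparing with the pair $(\Re\omega,q(\Re\omega))$ shows that $\Re Z=O(1)$ for $\eta\le\eta_1$. This proves \eqref{eq:O}.

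For $f=0$, we get $v'(0)/v(0)=Z_0(0)+O(1)$. Put $s=\kappa(1+h)/Q$. Then \eqref{eq:chain0} and \eqref{eq:chain1} give, at $y=0$,
\[
g'=(-s+O(1))g,\qquad g''=(s^2+O(\Lambda))g,\qquad Qg'''+\kappa g''=(-\kappa hs^2+O(\Lambda^2))g .
\]
By \eqref{eq:F}, $F(\bd^\inn)=(-\kappa hs^4+O(\Lambda^4))g(0)^2$, and the leading term has size $\Lambda^5$.
\end{proof}

\subsection{The energy inequality}
We now consider admissible pairs with
\begin{equation}\label{eq:regime}
\Lambda\ge\Lambda_0,\qquad|\lambda|\ge\tfrac12\delta\Lambda^2 .
\end{equation}
We use the notation
\[
Y=(\Psi,\Lambda^{-1}\dot\Psi),\qquad \fe=|\dot\Psi|^2+(|\sigma|^2+\Lambda^2Q)|\Psi|^2,\qquad \ff=\Lambda^2(|f|+|f'|+|f''|).
\]
Since $\tilde f=Q^2E^2f$ and $|E|\le1$, the equations \eqref{eq:chain} become
\begin{subequations}\label{eq:RW}
\begin{align}
Q\Psi+(2\kappa-Q')\gamma_1+(\tfrac12Q''-3\kappa'-\lambda)\gamma_0&=O(Q\ff/\Lambda),\label{eq:RW0}\\
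\dot\Psi+\kappa\Psi-(\tfrac12Q''+\kappa'+\lambda)\gamma_1+(\tfrac12Q'''-6\kappa_2)\gamma_0&=O(Q\ff),\label{eq:RW1}\\
\ddot\Psi+V\Psi-Q\big(\tfrac12Q''\Psi+8\kappa_2\gamma_1-12Q_4\gamma_0\big)&=O(Q\ff).\label{eq:RW2}
\end{align}
\end{subequations}
The first two form a linear system for $(\gamma_0,\gamma_1)$ with determinant $\lambda^2+O(\Lambda^3)$. Since $|\kappa|\lesssim|\sigma|+\Lambda Q$, they give
\begin{equation}\label{eq:gamma}
\Lambda|\gamma_0|+|\gamma_1|\lesssim\Lambda^{-2}(\fe^{1/2}+Q\ff).
\end{equation}
Inserting this into \eqref{eq:RW2}, we find
\begin{equation}\label{eq:schr}
\ddot\Psi+V\Psi=Q\cdot O(|Y|+\ff).
\end{equation}
The error in \eqref{eq:schr} is small, but it is much larger than the expected width of the resonances. The next proposition shows that it does not affect the energy balance.

\begin{proposition}\label{prop:energy}
Assume \eqref{eq:regime} and let $\cE=(\Re\sigma)\cJ-\eta\Re(\dot\Psi\bar\Psi)$. Then
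\begin{equation}\label{eq:energy}
c\,\eta\int_0^\infty\fe\dd z+\cE(\infty)\le\cE(0)+C\int_0^1\big(\Lambda\ff|\Psi|+\ff^2\big)\dd y .
\end{equation}
Here $\cE(\infty)=0$ if $\eta>0$. If $\eta=0$, the first term is omitted and $\cE(\infty)=(1+a^2)\sigma^2\Psi_\infty^2$.
\end{proposition}

\begin{proof}
We have $\Im(\bar\sigma V)=\eta(V_2|\sigma|^2-V_0)$. By \eqref{eq:RW2},
\begin{align*}
\p_z\Im(\bar\sigma\dot\Psi\bar\Psi)={}&-\eta\Big(|\dot\Psi|^2+\big(V_2|\sigma|^2-V_0+\tfrac12QQ''\big)|\Psi|^2\Big)\\
&+Q\Im\big(\bar\sigma(8\kappa_2\gamma_1-12Q_4\gamma_0)\bar\Psi\big)+O(\Lambda Q\ff|\Psi|).
\end{align*}
The first line is at most $-c\eta\fe$, by Lemma~\ref{lem:freq}(1). Since $\Re\kappa_2=a^2\eta$, the first term in the second line equals
\begin{equation}\label{eq:coupling}
(\Re\sigma)Q\big(8(\Im\kappa_2)\Re(\gamma_1\bar\Psi)-12Q_4\Im(\gamma_0\bar\Psi)\big)+O\big(\eta Q(\Lambda|\gamma_1|+|\gamma_0|)|\Psi|\big).
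\end{equation}
On the other hand, $\dot\gamma_0=Q\gamma_1+\kappa\gamma_0$, $\dot\gamma_1=Q\Psi+\kappa\gamma_1$ and $\Re\kappa=\eta K_1$. Hence
\[
\p_z|\gamma_1|^2=2Q\Re(\gamma_1\bar\Psi)+2\eta K_1|\gamma_1|^2,\quad
\p_z\Im(\gamma_0\bar\gamma_1)=Q\Im(\gamma_0\bar\Psi)+2\eta K_1\Im(\gamma_0\bar\gamma_1).
\]
Thus the derivatives of the last two terms of $(\Re\sigma)\cJ$ cancel the main part of \eqref{eq:coupling} exactly. By \eqref{eq:gamma}, all remaining terms with a factor $\eta$ are $O(\eta\Lambda^{-2}(\fe+Q^2\ff^2))$. For large $\Lambda$, we obtain
\[
\dot\cE\le-c\eta\fe+CQ(\Lambda\ff|\Psi|+\ff^2).
\]
We integrate this inequality. The limit at the horizon is given by \eqref{eq:Psi} and \eqref{eq:flux}.
\end{proof}

\begin{lemma}\label{lem:bdry}
Assume \eqref{eq:regime} and $f=0$. At $y=0$, one has
\begin{equation}\label{eq:Fasym}
F=\Psi\dot\Psi+O(\Lambda^{-1}|Y|^2)\qquad\text{and}\qquad|\cE|\lesssim\Lambda|F|+\eta|Y|^2 .
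\end{equation}
\end{lemma}

\begin{proof}
At $y=0$, the equations \eqref{eq:RW0} and \eqref{eq:RW1} express $\gamma_0$ and $\gamma_1$ as linear forms in $Y$, of sizes $O(\Lambda^{-2})$ and $O(\Lambda^{-1})$. By \eqref{eq:F},
\[
F=\Psi\dot\Psi+3Q_3\gamma_0\Psi+4\kappa_2\gamma_1^2-12Q_4\gamma_0\gamma_1 .
\]
This gives the first claim. In the same way, $\cJ=\Im(\dot\Psi\bar\Psi)+O(\Lambda^{-1}|Y|^2)$, which proves the second claim for $\eta\ge1$.

Let $\eta\le1$. Denote by $F_0$ and $\cJ_0$ the forms in $Y$ belonging to the real pair $(\Re\omega,q(\Re\omega))$. Passing to this pair changes $\omega$ by $\eta$ and $\lambda$ by $O(\eta\Lambda)$. It changes only the lower order terms of the forms, so
\[
|F-F_0|+|\cJ-\cJ_0|\lesssim\eta\Lambda^{-2}|Y|^2 .
\]
By the first claim, $F_0=\Lambda\ell_1\ell_2$ with linear forms $\ell_i=Y_i+O(\Lambda^{-2}|Y|)$. At the real pair, \eqref{eq:B} gives $B=\lambda^4+O(\Lambda^6)>0$. By Lemma~\ref{lem:iso}, the Hermitian form $\cJ_0$ vanishes on the kernel of each $\ell_i$. Its size is $O(\Lambda)$, so
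\[
|\cJ_0|\lesssim\Lambda|Y|\min(|\ell_1|,|\ell_2|)\lesssim|F_0| .
\]
Together with $|\dot\Psi\bar\Psi|\le|F|+C\Lambda^{-1}|Y|^2$, this completes the proof.
\end{proof}

\subsection{Control by the boundary data}

\begin{proposition}\label{prop:O}
For every $\eta_1>0$, the estimate \eqref{eq:O} holds uniformly for all admissible pairs with $\eta\le\eta_1$.
\end{proposition}

\begin{proof}
For bounded $\Lambda$, this follows from \eqref{eq:near} and Gronwall's inequality. By Lemma~\ref{lem:WKB}, we may therefore assume $\Lambda\ge2\Lambda_0$ and $|\lambda|\ge\delta\Lambda^2$. The nearby pairs used below then satisfy \eqref{eq:regime}. Let $D=|\bd(v)|+\norm f_{H^2}$, so that
\[
|Y(0)|^2+|\cE(0)|+\norm\ff_{L^2}^2\lesssim\Lambda^ND^2 .
\]
On $[0,1-c\Lambda^{-4}]$, we have $|v|\lesssim\Lambda^N|\gamma_0|$. By \eqref{eq:near} and \eqref{eq:gamma}, it suffices to show that $\norm Y_{L^2}\lesssim\Lambda^ND$.

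(1) Let $\eta=0$, so that $V$ is real and $\lambda>0$. For a large constant $C_1$, let $I=\{y:V+C_1Q<0\}$. We claim that $I$ is an interval. Indeed,
\[
(V+C_1Q)'=y(s_0+s_1y+s_2y^2)\qquad\text{with }s_1=6M(\lambda-C_1)>0,
\]
and $V+C_1Q\ge0$ at $y=1$. If $I$ had two components, the quadratic would take the signs $+,-,+$ on $(0,1)$. This would force $s_1<0$.

Multiply \eqref{eq:schr} by $\bar\Psi$ and integrate over $I$ with respect to $z$. For large $C_1$, the term $Q|Y||\Psi|$ can be absorbed, and we get
\begin{equation}\label{eq:barrier}
\int_I|Y|^2\dd y\lesssim\sum_{\p I}|\dot\Psi\bar\Psi|+\norm\ff_{L^2}^2 .
\end{equation}

(2) Let $\sigma=0$. Then $I=[0,1)$ by Lemma~\ref{lem:freq}(1), and $\dot\Psi\bar\Psi\to0$ at the horizon. Hence \eqref{eq:barrier} proves \eqref{eq:O}. By Lemma~\ref{lem:red}, \eqref{eq:O} then holds for $|\sigma|\le\Lambda^{-N_1}$, for some $N_1$.

(3) Let $\eta=0$ and $|\sigma|\ge\Lambda^{-N_1}$. On the complement of $I$, set $\rho=V+(C_1+1)Q$. There we have $\rho\ge Q$ and $\rho\ge\sigma^2-C\Lambda^2Q$, so $\Lambda^{-N}\lesssim\rho\lesssim\Lambda^2$. Since $\rho$ is a polynomial in $y$ of degree at most four, the total variation of $\log\rho$ is $O(\log\Lambda)$. By \eqref{eq:schr}, the function $U=(|\dot\Psi|^2+\rho|\Psi|^2)^{1/2}$ satisfies
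\[
|\dot U|\le\big(|\dot\rho|/\rho+CQ^{1/2}\big)U+CQ\ff ,
\]
and $\int Q^{1/2}\dd z<\infty$. Each component of the complement of $I$ contains $y=0$ or $y=1$. Gronwall's inequality, started at these points, gives $|Y|\lesssim\Lambda^N(D+\Psi_\infty)$ outside $I$. With \eqref{eq:barrier}, we obtain
\[
\norm Y_{L^2}\lesssim\Lambda^N(D+\Psi_\infty).
\]
By \eqref{eq:energy}, $\Psi_\infty^2\lesssim\Lambda^N(D^2+D\norm Y_{L^2})$. These two inequalities give the claim.

(4) We have now proved \eqref{eq:O} for $\eta=0$. By Lemma~\ref{lem:red}, it extends to $\eta\le\Lambda^{-N_2}$, for some $N_2$. For larger $\eta$, it follows from \eqref{eq:energy}, since $\Lambda^2\norm Y_{L^2}^2\lesssim\int\fe\dd z$.
\end{proof}

\subsection{Lower bounds for the boundary form}

\begin{proposition}\label{prop:Phi}
For admissible pairs with $\Lambda\ge\Lambda_0$, one has
\begin{enumerate}
\item $\Phi\gtrsim\min(\eta,1)$ if $\eta>0$,
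\item $\Phi\gtrsim\e^{-C(|\omega|+|m|)}$ if $\eta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:WKB}, we may assume \eqref{eq:regime}. Let $v=v^\inn$. By \eqref{eq:gamma}, $|\bd^\inn|\lesssim|Y(0)|$. By \eqref{eq:schr}, $|\dot Y|\lesssim\Lambda|Y|$, so $|Y|$ is comparable to $|Y(0)|$ for $z\le1/\Lambda$.

(1) It follows that $\int\fe\dd z\gtrsim\Lambda|Y(0)|^2$. Then \eqref{eq:energy} and \eqref{eq:Fasym} give
\[
\eta\Lambda|Y(0)|^2\lesssim\Lambda|F|+\eta|Y(0)|^2 ,
\]
and the last term can be absorbed.

(2) Let $\delta_1>0$ be small, and suppose first that $|\sigma|\le\delta_1\Lambda$. By Lemma~\ref{lem:freq}(1), $V\le-c\Lambda^2$ for $y\le1/2$. There, the function $\pi=\Re(\dot\Psi\bar\Psi)$ satisfies
\[
\dot\pi\ge c\Lambda^2|Y|^2\ge c\Lambda|\pi| .
\]
Suppose that $\pi(0)\ge-\epsilon\Lambda|Y(0)|^2$, with $\epsilon$ small and fixed. Then $\pi\gtrsim\Lambda|Y(0)|^2$ at $z=1/\Lambda$, and hence $\pi\gtrsim\e^{c\Lambda}|Y(0)|^2$ at $y=1/2$. For large $\Lambda$, this contradicts the polynomial bound given by Proposition~\ref{prop:O} and Lemma~\ref{lem:red}. Therefore $|\Psi\dot\Psi|\ge\epsilon\Lambda|Y|^2$ at $y=0$, and $\Phi\gtrsim1$ by \eqref{eq:Fasym}.

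Suppose now that $|\sigma|\ge\delta_1\Lambda$, so that $\Lambda\lesssim|\omega|+|m|$. By \eqref{eq:schr}, $\ddot\Psi+K(1)^2\Psi=O(\Lambda^2Q|Y|)$. Hence the logarithmic derivative of $|\dot\Psi|^2+K(1)^2|\Psi|^2$ is $O(\Lambda Q)$, and $|Y(0)|\lesssim\e^{C\Lambda}\Psi_\infty$. Finally, $\sigma^2\Psi_\infty^2\lesssim\Lambda|F|$ by \eqref{eq:energy} and \eqref{eq:Fasym}.
\end{proof}

\section{Bounded frequencies}\label{sec:low}

At bounded frequencies, we only need to know that $\Phi$ does not vanish on the spectrum of $A(\omega)$. We follow the scheme of the mode stability proof in \cite{GH}: a conservation law at real frequencies, an elliptic estimate at $\sigma=0$, and a deformation to $a=0$. Lemma~\ref{lem:ang} allows us to do so on all of $\fP$, and Proposition~\ref{prop:Phi} prevents zeros from entering at infinity during the deformation.

\begin{proposition}\label{prop:low}
If $\Im\omega\ge0$ and $\lambda$ is an eigenvalue of $A(\omega)$, then $\Phi(\omega,\lambda)>0$.
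\end{proposition}

\begin{proof}
Suppose that $F(\bd^\inn)=0$, and let $v=v^\inn$.

(1) Let $\omega$ be real and $\sigma\ne0$. By Lemmas~\ref{lem:Bpos} and \ref{lem:iso}, the conserved quantity $\cJ$ vanishes. This contradicts \eqref{eq:flux}.

(2) Let $\sigma=0$. Then $K=\omega_+(1-y^2)$, and $R=QEv=Q^{-1}E^{-1}g$ is smooth and vanishes at $y=1$. By Lemmas~\ref{lem:Bpos} and \ref{lem:iso}, $\Re(\bar RR')=0$ at $y=0$. Multiplying \eqref{eq:R} by $\bar R$ and taking real parts gives
\begin{equation}\label{eq:stat}
\int_0^1Q|R'|^2+\Big(\lambda-\frac{K^2}{Q}+\frac{Q'^2}{Q}-\tfrac32Q''\Big)|R|^2\dd y=0 .
\end{equation}
Let $u_0=(1-y)^2(1+2y)$ and $R_0=u_0/Q$. Then $R_0'(0)=0$, and
\begin{align*}
-\frac{(QR_0')'}{R_0}+\frac{Q'^2}{Q}-\tfrac32Q''&=-\frac{Qu_0''-Q'u_0'+\frac12Q''u_0}{u_0}\\
&=\frac{6k^2-b+(b+3a^2+3k^2)y}{1+2y}.
\end{align*}
Expanding $\int Q|R'-RR_0'/R_0|^2\ge0$ shows that $\int Q|R'|^2\ge-\int(QR_0')'R_0^{-1}|R|^2$. By \eqref{eq:Qlow} and Lemma~\ref{lem:ang}, $\lambda-K^2/Q\ge b-6ak$. The left-hand side of \eqref{eq:stat} is therefore at least
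\[
\int_0^1\frac{6k(k-a)+3y\big((1-ak)^2+(k-a)^2\big)}{1+2y}\,|R|^2\dd y>0,
\]
which is a contradiction.

(3) Let $\eta>0$ and $(a,k)=(0,1)$. We argue as in \cite{GH}. Here $\kappa=-\ii\omega$ is constant, $Q=1+y^2-2y^3$ and $\lambda=l(l+1)-1\ge5$. The equation \eqref{eq:chain2} becomes
\[
\ddot\Psi=\big(\kappa^2+Q(\lambda+1-6y)\big)\Psi ,
\]
and $F=\Psi(\dot\Psi-6g)$ at $y=0$. If the second factor vanishes, \eqref{eq:chain0} and \eqref{eq:chain1} give
\[
\dot\Psi=\frac{6(\lambda+1+2\kappa^2)}{\lambda^2-1}\,\Psi\qquad\text{at }y=0.
\]
Thus, in both cases,
\[
\int_0^\infty|\dot\Psi|^2+\big(\kappa^2+Q(\lambda+1-6y)\big)|\Psi|^2\dd z+\frac{6(\lambda+1+2\kappa^2)}{\lambda^2-1}|\Psi(0)|^2=0 .
\]
Since $\Psi\not\equiv0$, the number $\kappa^2$ is real and negative. This contradicts $\Re\kappa=\eta>0$.

(4) Let $\eta>0$ and $(a,k)\in\fP$. Fix $m$, and join $(a,k)$ to $(0,1)$ by a path in $\fP$. Let $D(\omega,\lambda)$ be the Wronskian of the two normalized Frobenius solutions of the angular equation which are regular at $x=1$ and at $x=-1$. It is entire, it is continuous along the path, and it vanishes exactly at the eigenvalues.

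Consider the holomorphic map $(\omega,\lambda)\mapsto(F(\bd^\inn),D)$ on $\Omega=\{\eta>0,\ \Lambda<\Lambda_0+1\}$, with $\Lambda_0$ uniform along the path. By (1), (2) and Proposition~\ref{prop:Phi}(1), all its zeros with $\eta\ge0$ lie in $\Omega$. Its degree on $\Omega$ is therefore constant along the path, and equal to zero by (3). The zero set is a compact analytic subset of $\Omega$, hence finite. Each isolated zero of a holomorphic map has positive local degree \cite[Chapter 5]{GrHa}. So there are no zeros.
\end{proof}

\section{The resolvent}\label{sec:resolvent}

\subsection{The radial resolvent}
Let $g^\inn$ belong to $v^\inn$. For smooth $v$ and $f=(L_--\lambda)v$, we have the Lagrange identity
\[
\big(Q(g^\inn v'-(g^\inn)'v)+2(Q'-\kappa)g^\inn v\big)'=g^\inn f .
\]
The bracket vanishes at $y=1$ and equals $Q(0)^{-1}\det(\bd^\inn,\bd(v))$ at $y=0$. Whenever \eqref{eq:O} holds, we therefore have
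\begin{equation}\label{eq:det}
|\det(\bd^\inn,\bd(v))|\lesssim\Lambda^N|\bd^\inn|\,\norm f_{L^2}.
\end{equation}

\begin{lemma}\label{lem:phi}
Let $(\omega_0,\lambda_0)$ be admissible with $\Im\omega_0\le\eta_1$. On a polydisc of radius $c\Lambda^{-N}$ about this point, there is a holomorphic function $\phi$ with $\Phi\le|\phi|\le4\Phi$. Its derivatives of order at most two are $O(\Lambda^N)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:det} at $(\omega_0,\lambda_0)$ to the function $v=v^\inn(\omega,\lambda)$. By Proposition~\ref{prop:O} and Lemma~\ref{lem:red}, the angle between $\bd^\inn(\omega,\lambda)$ and $\bd^\inn(\omega_0,\lambda_0)$ is $O(\Lambda^N(|\omega-\omega_0|+|\lambda-\lambda_0|))$. Let $\ell$ be the scalar product with the unit vector in the direction of $\bd^\inn(\omega_0,\lambda_0)$. On a polydisc of the stated size, $|\ell(\bd^\inn)|\ge|\bd^\inn|/2$. We set $\phi=F(\bd^\inn)/\ell(\bd^\inn)^2$. It is $O(\Lambda^N)$, and Cauchy's estimates apply.
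\end{proof}

\begin{proposition}\label{prop:radial}
Suppose that \eqref{eq:O} holds at $(\omega,\lambda)$ and that $\Phi(\omega,\lambda)>0$. For every $\bff=(f_+,f_-,b_0,b_1)$ with smooth $f_\pm$, there is a unique smooth solution of $\cP(\omega,\lambda)(u,v)=\bff$. It satisfies
\begin{equation}\label{eq:radial}
\norm{(u,v)}_{H^j}\lesssim\Lambda^{N_j}(1+\Phi^{-1})\big(\norm{(f_+,f_-)}_{H^{j+6}}+|b_0|+|b_1|\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $D$ denote the last bracket in \eqref{eq:radial} for $j=0$, and rescale $v^\inn$ so that $|\bd^\inn|=1$. By \eqref{eq:det}, $\bd(v)=s\,\bd^\inn+O(\Lambda^ND)$ for some $s\in\cc$. The boundary conditions then give
\[
\cW(g^\inn,u)(0)=2sF(\bd^\inn)+O(\Lambda^ND).
\]
At $y=1$, the current $\cW(g^\inn,u)$ vanishes. Indeed, by \eqref{eq:Psi}, each of $g^\inn$, $(g^\inn)'$, $Q(g^\inn)''$ and $Q(g^\inn)'''+2\kappa(g^\inn)''$ is $O(Q|E|^2)$. By Lemma~\ref{lem:W}, \eqref{eq:O} and Lemma~\ref{lem:red}, it follows that $|s|\Phi\lesssim\Lambda^ND$. This bounds the Cauchy data of $u$ and $v$ at $y=0$.

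Now \eqref{eq:O} and Lemma~\ref{lem:red} bound $v$. They also bound $u''''$, which solves $(L_--\lambda)u''''=f_+''''$ by \eqref{eq:TS}. Integrating four times from $y=0$ bounds $u$.

For existence, note that the equations for $v$ and $u''''$ each have a one-dimensional affine space of smooth solutions. This leaves six free parameters in $(u,v)$. The function $(L_+-\lambda)u-f_+$ is then a cubic polynomial. Its vanishing and the two boundary conditions are six linear equations, so uniqueness implies existence.
\end{proof}

We denote the solution operator by $\mathsf g(\omega,\lambda)$. By \eqref{eq:radial} and the resolvent identity, it is holomorphic on open sets where the hypotheses hold locally uniformly.

\subsection{Integrability on the real axis}
We write $\Phi_l(\omega)=\Phi(\omega,\lambda_l(\omega))$ for real $\omega$, and $\Lambda_l(\omega)$ for the corresponding value of $\Lambda$. Since $|\lambda_l'|\lesssim\Lambda_l$, the function $\Lambda_l$ varies by a bounded factor on unit intervals. By Proposition~\ref{prop:Phi} for $\Lambda\ge\Lambda_0$, and by Proposition~\ref{prop:low} and compactness otherwise,
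\begin{equation}\label{eq:exp}
\Phi_l(\omega)\gtrsim\e^{-C(|\omega|+|m|)} .
\end{equation}
The next proposition shows that $\Phi_l$ is this small only on very short intervals.

\begin{proposition}\label{prop:L1}
For all $m$, $l$ and $\omega_0\in\rr$, one has
\[
\int_{\omega_0}^{\omega_0+1}\frac{\dd\omega}{\Phi_l(\omega)}\lesssim\Lambda_l(\omega_0)^N .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:exp}, we may assume that $\Lambda=\Lambda_l(\omega_0)$ is large. It suffices to treat an interval $I$ of length $\Lambda^{-N_1}$, where $N_1$ will be fixed below. Let $\phi$ be the function of Lemma~\ref{lem:phi} at a point of the curve $\omega\mapsto(\omega,\lambda_l(\omega))$ over $I$.

For $\omega_1\in I$, consider $q(\omega)=\langle S_l(\omega_1),A(\omega)S_l(\omega_1)\rangle\in\cQ_m$. This parabola is tangent to the curve: $q(\omega_1)=\lambda_l(\omega_1)$ and $q'(\omega_1)=\lambda_l'(\omega_1)$. By Proposition~\ref{prop:Phi}(1) and Taylor's formula,
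\[
c\eta\le\big|\phi(\omega_1+\ii\eta,q(\omega_1+\ii\eta))\big|\le|\phi|+\eta\,|\p_\omega\phi+\lambda_l'(\omega_1)\p_\lambda\phi|+C\Lambda^N\eta^2
\]
for $0<\eta\le c\Lambda^{-N}$. On the right, $\phi$ and its derivatives are evaluated at $(\omega_1,\lambda_l(\omega_1))$. Taking $\eta$ to be a large negative power of $\Lambda$, we find $N_2$, independent of $N_1$, such that
\[
|\phi|+|\p_\omega\phi+\lambda_l'(\omega_1)\p_\lambda\phi|\ge\Lambda^{-N_2}\qquad\text{for all }\omega_1\in I .
\]
Choose $N_1$ so large that $\phi$, $\p_\omega\phi$ and $\Lambda\p_\lambda\phi$ vary by $o(\Lambda^{-N_2})$ on the convex hull of the curve over $I$. If $|\phi|\ge\frac14\Lambda^{-N_2}$ along the whole curve, we are done. Otherwise,
\[
|\p_\omega\phi+\lambda_l'(\omega_1)\p_\lambda\phi|\ge\tfrac12\Lambda^{-N_2}\qquad\text{for all }\omega_1\in I .
\]
By the mean value theorem, the slope of any chord of the curve is $\lambda_l'(\omega_1)$ for some $\omega_1\in I$. Integrating along the chord, we obtain
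\[
\big|\phi(\omega,\lambda_l(\omega))-\phi(\tilde\omega,\lambda_l(\tilde\omega))\big|\ge\tfrac14\Lambda^{-N_2}|\omega-\tilde\omega|\qquad\text{for }\omega,\tilde\omega\in\bar I .
\]
Let $\tilde\omega$ be a point where $|\phi|$ is minimal on this part of the curve. With \eqref{eq:exp}, we get
\[
\Phi_l(\omega)\gtrsim\Lambda^{-N_2}|\omega-\tilde\omega|+\e^{-C\Lambda}.
\]
Hence $\int_I\Phi_l^{-1}\dd\omega\lesssim\Lambda^{N_2+1}$.
\end{proof}

\subsection{Continuation to the real axis}
We write $\norm\cdot_j$ for the $H^j$-norm on $[0,1]\times\sph$, with the $H^j(\sph)$-norm on the boundary components of $\bff$.

\begin{proposition}\label{prop:G}
Fix $m$ and $\eta_1>0$. For $0\le\Im\omega\le\eta_1$, the operator $\cP(\omega)$ has an inverse $G_m(\omega)$ on smooth sections of azimuthal number $m$. It is continuous in this strip and holomorphic in its interior. It satisfies
\[
\norm{G_m(\omega)\bff}_j\le C\e^{C|\omega|}\norm\bff_{N},
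\]
with $C$ and $N$ depending on $j$, $m$ and $\eta_1$.
\end{proposition}

\begin{proof}
Let $W(\omega)$ be the numerical range of $A(\omega)$. It lies in the half-strip $\Re\lambda\ge-C\jb\omega^2$, $|\Im\lambda|\le C\jb\omega$. Outside its closure, the resolvent of $A(\omega)$ is bounded by $1/\operatorname{dist}(\lambda,W(\omega))$.

Let $\lambda\in W(\omega)$ with $\Lambda\ge2\Lambda_0$, and put $\varrho=c\Lambda^{-N}\e^{-C|\omega|}$. We claim that $\Phi(\omega,\lambda)\gtrsim\varrho$. If $\eta\ge\varrho$, this is Proposition~\ref{prop:Phi}(1). Otherwise it follows from Proposition~\ref{prop:Phi}(2) and Lemma~\ref{lem:phi}, for suitable constants in $\varrho$. We now decrease $\varrho$ by a further factor of the same type. By Lemma~\ref{lem:phi} and Proposition~\ref{prop:radial}, the operator $\mathsf g(\omega,\cdot)$ is then holomorphic within distance $\varrho$ of $\lambda$, with norm at most $C\Lambda^{N_j}\e^{C|\omega|}$ from $H^{j+6}$ to $H^j$.

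We next choose a neighbourhood $\cN$ of the spectrum of $A(\omega)$. If $|\omega|$ is large, then $\Lambda\ge2\Lambda_0$ on all of $W(\omega)$. We take a union of grid squares, of side comparable to $\varrho$, which contains the $\varrho/4$-neighbourhood of $W(\omega)$ and is contained in its $\varrho/2$-neighbourhood. In each strip $i\le\Re\lambda\le i+1$, its boundary has length $O(\jb\omega/\varrho)$.

Bounded $\omega$ are treated locally, near a given $\omega_0$. Choose a large $R$ such that the line $\Re\lambda=R$ contains no eigenvalue of $A(\omega_0)$. To the right of this line, we use the same construction. To its left, there are finitely many eigenvalues, and we surround them by small fixed discs. By Proposition~\ref{prop:low}, $\mathsf g$ is holomorphic on these discs for $\omega$ near $\omega_0$. The estimate \eqref{eq:O} holds there by \eqref{eq:near} and Gronwall's inequality.

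With $s=C\jb\omega^2$ large and $J$ a large integer, set
\[
G_m(\omega)\bff=\frac1{2\pi\ii}\int_{\p\cN}(\lambda+s)^{-J}\,\mathsf g(\omega,\lambda)\,(\lambda-A(\omega))^{-1}(A(\omega)+s)^J\bff\dd\lambda .
\]
The integral converges and satisfies the stated bound. Angular regularity follows by commuting with powers of $A(\omega)$. The difference $\cP(\omega)-\cP(\omega,\lambda)$ is given by $\lambda-A(\omega)$ in the first two components, and by zero in the others. When we apply $\cP(\omega)$ on either side of $G_m(\omega)$, this difference cancels the angular resolvent. Its contribution is holomorphic and decaying in $\cN$, and integrates to zero. The remaining term is the Cauchy integral for the identity. Thus $G_m(\omega)$ is the inverse of $\cP(\omega)$. Continuity and holomorphy follow from the bound and from
\begin{equation}\label{eq:resid}
G_m(\omega)-G_m(\tilde\omega)=G_m(\omega)\big(\cP(\tilde\omega)-\cP(\omega)\big)G_m(\tilde\omega).\qedhere
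\end{equation}
\end{proof}

For real $\omega$, we can expand in the eigenfunctions $S_l(\omega)$ instead. Let $\Pi_l(\omega)$ be the corresponding orthogonal projections. By ellipticity, $\norm{S_l}_{H^j(\sph)}\lesssim\Lambda_l^j$. Hence \eqref{eq:radial} gives
\begin{equation}\label{eq:sum}
\norm{G_m(\omega)\bff}_j\lesssim\sum_l\Lambda_l^{N_j}\big(1+\Phi_l(\omega)^{-1}\big)\norm{\Pi_l(\omega)\bff}_{H^{j+6}_yL^2(\sph)} ,
\end{equation}
uniformly in $m$. By Weyl's law for $A(0)$ and the bound on $q'$, the number of triples $(\omega_0,m,l)\in\zz^2\times\nn$ with $\Lambda_l(\omega_0)\le R$ grows at most polynomially in $R$. Powers of $\lambda_l$ can be absorbed by applying $A(\omega)$ to $\bff$. Thus \eqref{eq:sum} and \eqref{eq:exp} imply
\begin{equation}\label{eq:Gexp}
\norm{G_m(\omega)\bff}_j\le C_j\e^{C(|\omega|+|m|)}\norm\bff_{N_j}\qquad\text{for }\omega\in\rr,
\end{equation}
with $C$ independent of $j$.

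\section{Boundedness and decay}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(u,v)$ be a smooth solution. Choose a cutoff $\chi(\tau)$ which equals one for large $\tau$ and whose support lies in $\{t^*>0\}$. Set $\psi=\chi(u,v)$ and $\bff=\cP\psi$. The source $\bff$ is supported in a fixed compact interval of $\tau$. By Proposition~\ref{prop:wp}, its spacetime Sobolev norm of order $i$ is at most $C_i\sE_{i+2}(0)$. We denote by $\psi_m$ and $\bff_m$ the azimuthal components, and we write $\hat\bff_m(\omega)=\int\e^{\ii\omega\tau}\bff_m\dd\tau$. This is entire and decays rapidly in horizontal strips.

(1) We first represent $\psi_m$ as an integral over the real axis. Let $\eta_1$ be larger than the growth rates $C_1$ and $C_2$ in Proposition~\ref{prop:wp}. For $\Im\omega=\eta_1$, the transform $\hat\psi_m(\omega)$ exists in $H^2$ and solves $\cP(\omega)\hat\psi_m=\hat\bff_m$. Its difference with $G_m(\omega)\hat\bff_m$ generates a solution of class $H^2$ which grows like $\e^{\eta_1t^*}$, so the difference vanishes.

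We insert a factor $\e^{-\epsilon\omega^2}$ in the inversion formula. On the line $\Im\omega=\eta_1$, this is a convolution in $\tau$ with a Gaussian approximate identity. By Proposition~\ref{prop:G}, we may move the contour to the real axis. There the integrand is absolutely integrable without the Gaussian, as step (2) will show. Letting $\epsilon\to0$, we obtain
\begin{equation}\label{eq:rep}
\psi_m(\tau)=\frac1{2\pi}\int_\rr\e^{-\ii\omega\tau}\,G_m(\omega)\hat\bff_m(\omega)\dd\omega .
\end{equation}

(2) Let $\nu=(1+\omega^2+m^2)^{1/2}$. The compact support of $\bff$ in $\tau$ gives, for all $n,J\in\nn$,
\[
\nu^n\Lambda_l^{2J}\norm{\Pi_l(\omega)\hat\bff_m(\omega)}_{H^{j+6}_yL^2(\sph)}\lesssim\sE_{n+2J+j+8}(0),
\]
uniformly in $\omega$, $m$ and $l$. We insert this into \eqref{eq:sum}, apply Proposition~\ref{prop:L1} on each interval $[\omega_0,\omega_0+1]$ with $\omega_0\in\zz$, and sum. For $J$ large enough, depending only on $j$, this gives
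\begin{equation}\label{eq:L1}
\sum_m\int_\rr\nu^{n+j}\norm{G_m(\omega)\hat\bff_m(\omega)}_j\dd\omega\lesssim\sE_{n+N_j}(0).
\end{equation}
For $n=0$, \eqref{eq:rep} and \eqref{eq:L1} already prove boundedness.

(3) Let $\chi_0\in C_0^\infty(-2,2)$ be equal to one on $[-1,1]$, and let $R\ge1$. We split the sum over $m$ of \eqref{eq:rep} using $\chi_0(\nu/R)$. By \eqref{eq:L1}, the part with $1-\chi_0(\nu/R)$ and its first $j$ derivatives in $\tau$ are bounded in $H^j$ by $CR^{-n}\sE_{n+N_j}(0)$.

By \eqref{eq:resid} and \eqref{eq:Gexp}, the map $\omega\mapsto G_m(\omega)\hat\bff_m(\omega)\in H^j$ is Lipschitz on $\{\nu\le2R\}$. Its size and its Lipschitz constant are at most $C_j\e^{CR}\sE_{N_j}(0)$, after increasing $N_j$. We integrate by parts once in $\omega$ in the part with $\chi_0(\nu/R)$, and sum over $|m|\le2R$. Altogether,
\[
\sum_{i\le j}\norm{\p_\tau^i\psi(\tau)}_j\lesssim R^{-n}\sE_{n+N_j}(0)+\tau^{-1}\e^{C_*R}\sE_{N_j}(0)
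\]
for some $C_*>0$. For large $\tau$, we choose $R=(\log\tau)/(2C_*)$. The right-hand side is then at most $C(\log\tau)^{-n}\sE_{n+N_j}(0)$.

Finally, $t^*-\tau$ is smooth and bounded. Sobolev embedding on $[0,1]\times\sph$ thus gives \eqref{eq:main} for large $t^*$, after increasing $N_j$ once more. For bounded $t^*$, it follows from Proposition~\ref{prop:wp}.
\end{proof}

\appendix
\section{List of notations}

Background and operators:
\begin{itemize}
\item $Q$, $P$: radial and angular quartic polynomials of the metric
\item $K$, $H$: radial and angular frequency functions, $\kappa=-\ii K$
\item $L_\pm$, $L^\flat$, $A(\omega)$: radial and angular Teukolsky operators
\item $\cP$: the Teukolsky system together with its boundary conditions
\item $\mathsf g$, $G_m$: radial resolvent and resolvent at fixed $m$
\end{itemize}

Frequencies:
\begin{itemize}
\item $\sigma=\omega-\omega_+$: frequency with respect to the horizon generator, $\eta=\Im\omega$
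\item $\cQ_m$: expectation values of $A(\omega)$, as polynomials in $\omega$
\item $\Lambda$: total frequency
\end{itemize}

Fields and currents:
\begin{itemize}
\item $u$, $v$: regular Teukolsky fields, $g=Q^2E^2v$, $\bd(v)$: Cauchy data of $g$ at $y=0$
\item $\Psi$: the field of boost weight zero, $Y=(\Psi,\Lambda^{-1}\dot\Psi)$
\item $\cW$, $\cJ$, $\cE$: bilinear, Hermitian and energy currents
\item $F$, $\Phi$: the boundary form and its normalized size on the ingoing solution
\item $B$: the angular Teukolsky-Starobinsky constant
\end{itemize}

\end{document}
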